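\documentclass[11pt]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fB}{\mathfrak B}
\newcommand{\tL}{\widetilde{\mathfrak L}}
\newcommand{\tD}{\widetilde{\mathfrak D}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Cbar}{\overline C}
\newcommand{\vir}[1]{[#1]^{\mathrm{vir}}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
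\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title[Ghost contractions and the degeneration formula]{Curve counting in all genera:\\ ghost contractions {\it \&} the degeneration formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a degeneration formula for reduced Gromov--Witten invariants in every genus and every dimension. The reduced theory of a smooth pair is built from maps to expansions in which each contracted subcurve has been replaced by a singularity of the same genus. Locally on the moduli space, the singular curves can be chosen Gorenstein. Under a double point degeneration of the target, the reduced classes obey Jun Li's formula exactly, with no correction terms and no input from the ordinary theory. The same is true of the boundary relation attached to a point of tangency. The geometric input is that the blowup which contracts the ghosts is transverse to the boundary of the moduli of expansions.
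\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent In genus zero, the components contracted by a stable map form rational trees, and they create no new obstructions. In positive genus a contracted subcurve, or \textbf{ghost}, can absorb any amount of genus. A single line in $\PP^3$ then contributes to the Gromov--Witten invariants of every genus.

\textbf{Reduced} Gromov--Witten theory is designed to discard these contributions. In genus one it was created by Zinger and Vakil--Zinger \cite{Zinger,VZ}, and recast by Ranganathan--Santos-Parker--Wise as a theory of maps from curves with elliptic singularities \cite{RSPW}. Battistella--Nabijou--Ranganathan \cite{BNR} pointed out that it lacked two basic tools of the ordinary theory: relative invariants and a degeneration formula. They constructed relative invariants in genus one for very ample pairs, proved a recursion in the contact orders, and proposed higher genus as the next direction.

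Their results do not cover a degeneration of the target, even in genus one. The double locus of such a degeneration has dual normal bundles in the two components, so in positive dimension it cannot be ample in both. We prove the degeneration formula here, with no hypothesis on the genus, the dimension or the positivity of the divisor.

\subsection{Results} Let $X$ be a smooth projective variety and $Y\subseteq X$ a smooth divisor, possibly empty. Write $\Gamma$ for a choice of genus $g$, interior markings, nonzero curve class, and contact orders $\alpha$ along $Y$. Let $\Mbar_\Gamma(X|Y)$ be Li's space of stable maps to expansions $X[k]$ \cite{Li1}. Our first result sets up the theory.

\begin{mainthm}\label{thmA}
There is a proper Deligne--Mumford stack $\cR_\Gamma(X|Y)$, projective over $\Mbar_\Gamma(X|Y)$, with a deformation invariant virtual class of the usual dimension. The two spaces and their virtual classes agree over the locus where no subcurve of positive genus is contracted. \'Etale locally on $\cR_\Gamma(X|Y)$ there is a diagram
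\[
\begin{tikzcd}
C\arrow{r}{\tau} & \Cbar\arrow{d}{\bar f} & G\arrow{l}[swap]{\rho}\\
& X[k] &
\end{tikzcd}
\]
in which $C$, $\Cbar$ and $G$ are flat families of curves of genus $g$, respectively nodal, reduced and Gorenstein. The map $\bar f$ is finite, and every subscheme $Z$ of a fibre of $G$ contracted by $\bar f\rho$ has $H^1(\OO_Z)=0$. For $g=1$ and $Y=\emptyset$, the resulting invariants are those of \cite{RSPW}.
\end{mainthm}

The construction also applies to disconnected curves and to rubber targets. Integrals against these classes are the \textbf{reduced invariants}.

Now let $W\to B$ be a projective morphism from a smooth variety to a smooth curve. Suppose it is smooth away from $0\in B$, and that $W_0=X_1\cup_YX_2$ is a transverse union of two smooth components. Fix $g$, $n$ and $0\neq\beta\in H_2(W,\mathbb Z)$. A \textbf{splitting} $\eta=(\Gamma_1,\Gamma_2)$ consists of discrete data for possibly disconnected relative maps to $(X_1,Y)$ and $(X_2,Y)$. The two sides have the same ordered contact orders $m_1,\dots,m_r$, and they glue to a connected curve with invariants $(g,n,\beta)$. Let $\Delta$ be the diagonal of $Y^r$. The following is our main result.

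\begin{mainthm}\label{thmB}
There is a Deligne--Mumford stack $\cR_{g,n}(W/B,\beta)$, proper over $B$ and equipped with a virtual class, which restricts over each $b\neq0$ to the reduced space and class of $W_b$. Over $0$ we have
\[
0^!\vir{\cR_{g,n}(W/B,\beta)}=\sum_{\eta}\frac{m_1\cdots m_r}{r!}\;\gl_{\eta*}\Delta^!\Big(\vir{\cR_{\Gamma_1}(X_1|Y)}\times\vir{\cR_{\Gamma_2}(X_2|Y)}\Big),
\]
where $\gl_\eta$ is the gluing morphism.
\end{mainthm}

This is the formula of \cite{Li2} with every virtual class replaced by its reduced counterpart. Its numerical form is Corollary~\ref{cor:numerical}. The same argument gives the boundary relation attached to a point of tangency.

\begin{mainthm}\label{thmC}
Let $x_j$ be a relative marking of contact order $\alpha_j$, and let $\psi_j$ be its cotangent class on the source of the expanded map. Then
\[
(\alpha_j\psi_j+\ev_j^*c_1(N_{Y|X}))\cap\vir{\cR_\Gamma(X|Y)}=\sum_\eta\frac{m_1\cdots m_r}{r!}\;\gl_{\eta*}\Delta^!\Big(\vir{\cR_{\Gamma_1}(X|Y)}\times\vir{\cR^{\leftrightarrow}_{\Gamma_2}}\Big).
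\]
The sum is over splittings of $\Gamma$ into a possibly empty part mapping to $(X,Y)$ and a part mapping to the rubber $\PP(N_{Y|X}\oplus\OO_Y)$.
\end{mainthm}

\subsection{Context and techniques} Several approaches to higher genus are available. In genus two, the main component of the space of stable maps to projective space was desingularised by Hu--Li--Niu \cite{HLN} and by Battistella--Carocci \cite{BC}, the latter using non-reduced Gorenstein curves. In all genera, Hu--Li \cite{HL} and Cobos Rabano--Mann--Manolache--Picciotto \cite{CMMP} define reduced invariants from a presentation of the target, by blowing up until certain direct images become locally free. In symplectic geometry, Xu \cite{Xu} has recently defined absolute reduced invariants in all genera by perturbation; see also \cite{ES}. We know of no degeneration formula for any of these invariants.

We borrow the Fitting blowup from \cite{HL,CMMP}, but apply it to the cohomology of the ghosts alone, so that it does not depend on the target. It produces finite maps from reduced curves, which are the one-dimensional branchvarieties of Alexeev--Knutson \cite{AK}. Trading a subcurve for a singularity of the same genus is central to the work of Smyth \cite{Smyth} and Bozlee \cite{Bozlee}, and cutting out the moduli space by a factorisation condition is the idea of \cite{RSPW}. The Gorenstein models rest on the classical fact that an anticanonical divisor in a Cohen--Macaulay scheme is Gorenstein.

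The proof of Theorem~\ref{thmB} follows the outline of \cite{Li2,AF,KLR}, in the language of universal targets from \cite{AMW}. The difficulty is that a blowup need not commute with restriction to a divisor. The special fibre could acquire components inside the exceptional locus, and each would contribute a correction term. Terms of this kind do occur in \cite{BNR}, where they are the divisors of type $\dag$. For our blowup they do not occur. A component contracted \emph{in the expansion} stays away from the double locus, and we show that the centre of the blowup can be defined without using the parameters that smooth the target (Lemma~\ref{lem:local}). No classification of the singularities is needed.

\subsection{Future directions} We do not obtain a desingularisation. The space $\cR_\Gamma(X|Y)$ can be obstructed even for projective space, for instance along multiple covers, and we do not claim that its invariants are always enumerative. Of the two factorisation conditions in \cite{BNR} we impose only the first, so that subcurves of positive genus may still cover fibres of the expansion. We therefore make no claim that our genus one relative class equals theirs. It would be useful to compute the difference, to compare the absolute invariants with those of \cite{Xu}, and to treat normal crossings degenerations.

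\subsection*{Conventions} Schemes and stacks are locally of finite type over $\CC$, and Chow groups have rational coefficients. We use the virtual pullbacks of \cite{Manolache}. They commute with proper pushforward, flat pullback and Gysin maps, and they compose for compatible obstruction theories \cite[\S4]{Manolache}; see also \cite{HW}. When taking cycles on an Artin stack, we replace it by a finite type open substack containing the image of the moduli space under discussion.

\section{Constructions and virtual classes}

\subsection{Curves and ghosts} Let $\pi\colon C\to S$ be a flat proper family of reduced curves. The fibres may be disconnected or empty.

\begin{dfn}
A \textbf{colouring} of $C$ is a choice, in each geometric fibre, of a set of irreducible components called \textbf{ghosts}, such that:
\begin{enumerate}
\item no connected component of a fibre is a union of ghosts;
\item \'etale locally on $S$, there is a relative effective Cartier divisor $D$ in the smooth locus of $\pi$ which meets exactly the non-ghost components of every fibre.
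\end{enumerate}
Such a divisor is called \textbf{adapted}.
\end{dfn}

A colouring of one fibre of a prestable family extends uniquely to an \'etale neighbourhood: choose a section through each non-ghost component. Hence coloured prestable curves form a stack \'etale over the stack $\mathfrak M$ of prestable curves. If a map to a projective family is non-constant on every connected component, its contracted components form a colouring.

For an adapted divisor, put $Q=R^1\pi_*\OO_{C\setminus D}$.

\begin{lemma}\label{lem:Q}
The sheaf $Q$ is coherent, commutes with base change, and is independent of $D$. If $S$ is Artinian local, then $Q$ depends only on an arbitrary open neighbourhood of the ghosts. If $S=\Spec\CC$ and $Z$ is the union of the ghosts, then $Q=H^1(\OO_Z)$.
\end{lemma}

\begin{proof}
Take $S$ affine. Then $Q=\varinjlim H^1(\OO_C(kD))$. The transition maps are surjective, so they are isomorphisms for $k\gg0$, and $Q$ is coherent. Top cohomology and direct limits commute with base change, so $Q$ does too.

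Suppose $S$ is Artinian local. Let $C^+$ be the union of the non-ghost components, and let $J\subseteq\OO_C$ be the ideal of sections supported on $C^+$. Since $C^+\setminus D$ is affine, $J$ has no higher cohomology on $C\setminus D$. The quotient $\OO_C/J$ is supported on the ghosts. Therefore
\begin{equation}\label{eq:artin}
Q=H^1(C,\OO_C/J),
\end{equation}
which proves the last two assertions.

Finally, let $D$ and $D'$ be adapted. Restriction gives a surjection from the sheaf defined by $D$ to the one defined by $D+D'$. By \eqref{eq:artin} it is bijective over every Artinian local subscheme of $S$. By Krull's intersection theorem it is bijective.
\end{proof}

\begin{dfn}
The \textbf{ghost ideal} $I\subseteq\OO_S$ is the zeroth Fitting ideal of $Q$.
\end{dfn}

The ghost ideal is compatible with base change. It vanishes exactly where some connected union of ghosts has positive genus.

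\subsection{Contraction} The ghosts can be contracted in a flat family as soon as $I$ is invertible.

\begin{prop}\label{prop:contract}
Suppose that $I$ is invertible. There is a unique proper $S$-morphism $\tau\colon C\to\Cbar$ with $\tau_*\OO_C=\OO_{\Cbar}$ whose positive-dimensional fibres are the maximal connected unions of ghosts. It is an isomorphism away from the ghosts, and has the following properties.
\begin{enumerate}
\item $\bar\pi\colon\Cbar\to S$ is a flat proper family of reduced curves, with $\chi(\OO_{\Cbar_s})=\chi(\OO_{C_s})$.
\item For every $T\to S$ there is an exact sequence, natural in $T$,
\[
0\to\OO_{\Cbar_T}\to\tau_{T*}\OO_{C_T}\to K_T\to0,
\]
where $K_T$ is supported on the image of the ghosts and $\bar\pi_*K_T=\Tor_1^{\OO_S}(Q,\OO_T)$.
\item If $I\OO_T$ is invertible, then $\tau_T$ is the contraction of $C_T$.
\item Where $Q=0$, we have $R\tau_*\OO_C=\OO_{\Cbar}$ after every base change.
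\end{enumerate}
\end{prop}

\begin{proof}
A proper morphism with $\tau_*\OO=\OO$ is determined by its fibres. We may therefore work \'etale locally, with $S$ affine and $D$ adapted.

Choose a presentation of $Q$ with $q$ generators. After shrinking $S$, one maximal minor generates $I$ and is a nonzerodivisor. By Cramer's rule, its $q$ columns span all the others. This gives a resolution
\begin{equation}\label{eq:res}
0\to\OO_S^q\xrightarrow{\ \theta\ }\OO_S^q\to Q\to0,\qquad I=(\det\theta).
\end{equation}

For $k\gg0$ the map $H^1(\OO((k-1)D))\to H^1(\OO(kD))$ is injective, so $H^0(\OO(kD))$ surjects onto $H^0(\OO_D(kD))$. Thus $\OO(kD)$ is globally generated. Let $\tau$ be the Stein factorisation of the morphism it defines. This contracts exactly the ghosts, and is an isomorphism elsewhere by Zariski's main theorem. The image of $D$ is relatively ample, with complement $\Spec A$, where $A=H^0(C\setminus D,\OO)$.

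The complex $K^\bullet=R\Gamma(C\setminus D,\OO)$ has Tor amplitude in $[0,1]$ and commutes with derived base change. Tensor the triangle $A\to K^\bullet\to Q[-1]$ with an $\OO_S$-module $M$. By \eqref{eq:res}, $\Tor_i(Q,M)=0$ for $i\geq2$. The long exact sequence gives $\Tor_1(A,M)=0$ and
\[
0\to A\otimes M\to H^0(K^\bullet\otimes^LM)\to\Tor_1(Q,M)\to0.
\]
So $A$ is flat, and (2) holds.

Taking $T$ to be a geometric point $s$ shows that $\OO_{\Cbar_s}$ embeds in a sheaf of reduced rings. Moreover, $\Tor_1(Q,k(s))$ and $Q\otimes k(s)$ have the same dimension, because $\theta$ is a square matrix. This proves (1). If $I\OO_T$ is invertible, then $\theta$ remains injective on $T$, so $K_T=0$. This proves (3). Finally $R^1\tau_*\OO_C$ is supported in $\Spec A$ and has global sections $Q$, which together with (2) proves (4).
\end{proof}

\subsection{Singularities and Gorenstein models} The curves $\Cbar_s$ are usually not Gorenstein. This can be remedied in every genus by adding rational components, which may be non-reduced, as they are in \cite{BC}.

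\begin{prop}\label{prop:gor}
Let $\Cbar\to S$ be a flat projective family of Cohen--Macaulay curves which are Gorenstein at their generic points, and let $s\in S$ be a closed point. After shrinking $S$ around $s$, there is a flat projective family of Gorenstein curves $G\to S$ and a morphism $\rho\colon G\to\Cbar$ such that:
\begin{enumerate}
\item $R\rho_*\OO_G=\OO_{\Cbar}$ after every base change;
\item every fibre of $\rho$ is a point or a line, and lines occur over finitely many points of each fibre of $\Cbar$.
\end{enumerate}
If $S$ is a smooth curve and $\Cbar$ is smooth over $S\setminus s$, then $\rho$ can be chosen to be an isomorphism over $S\setminus s$.
\end{prop}

\begin{proof}
Take $S$ affine. The relative dualising sheaf $\omega$ is flat over $S$, commutes with base change, and is invertible on an open set dense in each fibre. Choose a line bundle $L$ such that $\mathcal Hom(\omega,L)$ is globally generated. A general section $\sigma_0$ is an isomorphism at the generic points of $\Cbar_s$. After shrinking $S$, the same holds on every fibre. Let $\sigma_1$ be any second section. On $P=\Cbar\times\PP^1$ consider
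\[
\sigma=z_0\sigma_0+z_1\sigma_1\colon(\omega\otimes L^{-1})\boxtimes\OO(-1)\longrightarrow\OO_P,
\]
and let $G\subseteq P$ be the subscheme defined by its image.

On each fibre over $S$, the map $\sigma$ is generically an isomorphism and its source has no embedded points. It is therefore injective on fibres, and $G$ is flat over $S$. The ideal of a fibre of $G$ is locally isomorphic to the canonical module of the corresponding fibre of $P$. In a Cohen--Macaulay local ring, a proper ideal isomorphic to the canonical module has height one and Gorenstein quotient \cite[Proposition~3.3.18]{BH}. So the fibres of $G$ are Gorenstein curves.

Property (1) follows from $R\Gamma(\PP^1,\OO(-1))=0$. A fibre of $\rho$ is cut out of $\PP^1$ by linear forms, and is nonempty by (1). It is a point wherever $\sigma_0$ is an isomorphism. This proves (2).

For the last assertion, choose $\sigma_1$ nonzero at the zeros of $\sigma_0$ on the generic fibre. After shrinking $S$, the two sections have no common zero over $S\setminus s$, and there $G$ is the graph of a map to $\PP^1$.
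\end{proof}

If $\bar f$ is a finite map out of a fibre of $\Cbar$, then $R^1(\bar f\rho)_*\OO=0$. Since $R^1(\bar f\rho)_*$ is right exact, every contracted subscheme $Z$ of the corresponding fibre of $G$ has $H^1(\OO_Z)=0$.

\begin{cor}
Every family of non-constant maps from smooth connected curves to a projective variety $X$, over a punctured smooth curve $S\setminus s$, has a flat Gorenstein limit in which every contracted subscheme $Z$ has $H^1(\OO_Z)=0$. No base change is required.
\end{cor}

\begin{proof}
The total space is finite over $X\times(S\setminus s)$. Let $\Cbar$ be the normalisation of $X\times S$ in it. This is a normal surface, so its fibres are Cohen--Macaulay and generically Gorenstein. Apply Proposition~\ref{prop:gor}.
\end{proof}

By (1), maps from $G$ that contract the fibres of $\rho$ are the same as maps from $\Cbar$, and have the same deformation theory. We work with $\Cbar$ from now on, since it is canonical.

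\subsection{Relative geometry: expansions}\label{sec:exp} We treat three kinds of target together. Each has a smooth morphism to the quotient of a model by $\Gm$.
\begin{enumerate}
\item[(a)] A pair $(X,Y)$ maps to $[\Aff^1/\Gm]$, by the line bundle $\OO(Y)$ and its section.
\item[(b)] A degeneration $W\to B$ maps to $[\{xy=t\}/\Gm]$, by the equations of $X_1$ and $X_2$. Here $x,y$ have weights $1,-1$, and we shrink $B$ so that it has an \'etale coordinate $t$ vanishing only at $0$.
\item[(c)] The rubber target $\PP(N_{Y|X}\oplus\OO_Y)$ maps to $[\PP^1/\Gm]$.
\end{enumerate}

We recall the following from \cite{Li1,GV,ACFW}. In each case there is a smooth stack $\fT$ of expansions, with a universal family $\cW\to\fT$. A smooth chart of $\fT$ has coordinates $t_1,\dots,t_k$, one for each double divisor of the expansion, and in case (b) we have $t=t_1\cdots t_k$. Expanding the model and dividing by $\Gm$ gives a stack $\cE\to\fT$, and a smooth representable morphism
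\[
\cW\to\cE.
\]
Its relative tangent bundle $T^{\log}$ is pulled back from the logarithmic tangent bundle of the target, taken relative to $B$ in case (b).

Over a chart, $\cE$ is isomorphic to $[\{xy=t_i\}/\Gm]$ near its $i$th double point, and to $[\Aff^1/\Gm]$ near its boundary. The complement $\cE^\circ$ of the double points and the boundary is covered by open sets which embed as open subsets of the chart. We call them \textbf{sheets}. For an absolute target we take $\cE=\fT=\Spec\CC$.

\begin{dfn}
An object of $\fL$ over $S$ consists of a morphism $S\to\fT$, a coloured prestable curve $C$ with interior markings and relative markings $x_j$, and a morphism $\varphi\colon C\to\cE$ over $\fT$, such that:
\begin{enumerate}
\item the ghosts, the interior markings and the generic points of the fibres are sent to $\cE^\circ$;
\item the preimage of the boundary is the divisor $\sum\alpha_jx_j$;
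\item every point over the $i$th double point is a node, called \textbf{distinguished}, at which locally
\[
uv=s,\qquad(x,y)=(u^m,cv^m),\qquad t_i=cs^m,
\]
with $s\in\OO_S$ and $c\in\OO_S^\times$.
\end{enumerate}
\end{dfn}

Condition (3) is Li's predeformability, which is locally closed and independent of the choice of coordinates \cite[\S2]{Li1}. Thus $\fL$ is an algebraic stack. Apart from the colouring, it is the stack of maps to the universal target in \cite{AMW}.

Let $\Mbar_\Gamma$ be the stack of stable predeformable maps to $\cW$ with discrete data $\Gamma$. It is Deligne--Mumford and proper, over $B$ in case (b) \cite{Li1,GV}. We always assume that each connected component has a nonzero class or a relative marking, so that none is contracted. No component maps into a double divisor or the boundary, so a contracted component is disjoint from them. Colouring by the contracted components therefore defines a morphism
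\[
\Mbar_\Gamma\to\fL.
\]
Li's virtual class is the virtual pullback of $[\fL]$ for the obstruction theory dual to $R\pi_*f^*T^{\log}$ \cite{AMW}.

\subsection{Relative geometry: local structure} The next lemma separates the ghost ideal from the parameters of the target. In case (b) we only need it over $0$, since elsewhere $\fL$ is the product of $B\setminus0$ with the stack of coloured curves.

\begin{lemma}\label{lem:local}
Fix a $\CC$-point of $\fL$ with curve $C$. For each distinguished node $e$, let $i(e)$ be the double point under it and $m_e$ its contact order. Let $R$ be a power series ring which is versal for those deformations of the marked curve $C$ that preserve the distinguished nodes. Then
\[
\Lambda=R[[t_i,\,s_e,\,c_e-1]]\big/\big(t_{i(e)}-c_es_e^{m_e}\big)_e
\]
is a versal deformation ring of $\fL$ at this point, with $s_e$ the smoothing parameter of $e$. The ghost ideal of $\Lambda$ is generated by a nonzero ideal of $R$.
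\end{lemma}

\begin{proof}
\emph{The curve.} Let $U\subseteq C$ be the complement of the distinguished nodes. Let $V$ be an affine neighbourhood of these nodes containing no other special point. Starting from the family $C_R$, deform $U$ trivially in new variables $s_e$, and deform $V$ so that the node $e$ has equation $uv=s_e$. The intersection $U\cap V$ is smooth and affine, so the two deformations glue to all orders. The resulting family over $R[[s_e]]$ has surjective Kodaira--Spencer map, and is therefore a versal deformation of the marked curve.

\emph{The ideal.} Over each Artinian quotient of $R[[s_e]]$, this family agrees on $U$ with the pullback of $C_R$. The ghosts lie in $U$. By Lemma~\ref{lem:Q}, the two families have the same ghost ideal modulo every power of the maximal ideal, and hence the same ghost ideal. So this ideal is extended from $R$.

After normalising the distinguished nodes, each connected component of $C$ still contains a non-ghost component, because the branches at those nodes are not ghosts. All other nodes are smoothed over the generic point of $R$. The generic fibre thus has no ghosts, and the ideal is nonzero.

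\emph{The map.} Fix a deformation of the curve and of the point of $\fT$ over an Artinian ring $A$. On $U$ the map $\varphi$ extends uniquely, since $\cE^\circ\to\fT$ is \'etale and the map near $x_j$ is determined by the divisor $\alpha_jx_j$. At the node $e$, an extension has the form $(u^{m_e},c_ev^{m_e})$ with $c_e\in A^\times$ and $t_{i(e)}=c_es_e^{m_e}$. Every such $c_e$ gives an extension, by formal gluing. We scale $v$ so that $c_e=1$ at the closed point.

An isomorphism between the extensions given by $c$ and $c'$ is a unit
\[
\lambda=\lambda_0+\sum_{a>0}(\lambda_au^a+\lambda_{-a}v^a)
\]
satisfying $\lambda u^m=u^m$ and $c'\lambda v^m=cv^m$. The first equation gives $\lambda_0=1$ and $\lambda_a=0$ for $a>0$. The second then gives $c=c'$ and $\lambda_{-a}=0$. So the extensions have no automorphisms and are parametrised exactly by the $c_e$, subject to the stated equations.
\end{proof}

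The ring $\Lambda$ is finite and free over $R[[t_i,c_e-1]]$, and \'etale over it where $t_1\cdots t_k\neq0$. Consequently $\fL$ is reduced and flat over $\fT$, and the zero locus of $I$ is nowhere dense. The locus without distinguished nodes is dense and \'etale over $\mathfrak M\times\fT$, so $\fL$ has pure dimension $\dim\mathfrak M+\dim\fT$ for fixed discrete data.

\subsection{Relative geometry: factorisation} Put
\[
\tL=\operatorname{Bl}_I\fL.
\]
By Proposition~\ref{prop:contract}, the universal curve over $\tL$ has a contraction $\tau\colon C\to\Cbar$. The map $\varphi$ descends to $\bar\varphi\colon\Cbar\to\cE$. Indeed, a connected union of ghosts has a neighbourhood mapping to a single sheet, where $\varphi$ factors through the base. Since $\tau$ is proper, this neighbourhood can be taken to be the preimage of an open subset of $\Cbar$.

\begin{dfn}
The \textbf{reduced space} $\cR_\Gamma\subseteq\Mbar_\Gamma\times_\fL\tL$ is the substack on which the stable map $f\colon C\to\cW$ factors as $\bar f\circ\tau$. In the three cases of \S\ref{sec:exp} we write $\cR_\Gamma(X|Y)$, $\cR_{g,n}(W/B,\beta)$ and $\cR_\Gamma^{\leftrightarrow}$.
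\end{dfn}

\begin{lemma}\label{lem:closed}
The factorisation is unique when it exists, and $\cR_\Gamma$ is a closed substack.
\end{lemma}

\begin{proof}
Consider a $T$-point of the fibre product, and work locally on $T$. The map $f$ is constant on the fibres of the closed surjection $\tau_T$, so it descends as a continuous map. It descends as a morphism if and only if pullbacks of functions lie in the subsheaf $\OO_{\Cbar_T}\subseteq\tau_{T*}\OO_{C_T}$. This proves uniqueness.

The image of the ghosts in $\cW_T$ is finite over $T$, so we may assume it lies in an affine open set. Choose generators $h_a$ for the functions on this open set as an $\OO_T$-algebra. By Proposition~\ref{prop:contract}(2) and \eqref{eq:res}, each $f^*h_a$ determines a section of
\[
\bar\pi_*K_T=\ker(\theta\otimes\OO_T)\subseteq\OO_T^q,
\]
compatibly with base change. The map factors exactly when these sections vanish.
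\end{proof}

The map $\bar f$ is a lift of $\bar\varphi$ along $\cW\to\cE$. Conversely, any lift gives a predeformable map $\bar f\tau$. Finiteness of $\bar f$, stability, and the discrete data are open conditions. Therefore
\[
p\colon\cR_\Gamma\to\tL
\]
is an open substack of the space of sections of the smooth morphism $\cW\times_\cE\Cbar\to\Cbar$. It carries the usual relative perfect obstruction theory
\begin{equation}\label{eq:pot}
(R\bar\pi_*\bar f^*T^{\log})^\vee\longrightarrow\mathbb L_p.
\end{equation}
The construction is that of \cite[\S6]{BF}; equivalently, it comes from the derived space of sections, as in \cite{STV}. It does not require Gorenstein fibres. For a flat proper family and a perfect complex $F$, the projection formula gives $\operatorname{Hom}(F,\bar\pi^*M)=\operatorname{Hom}((R\bar\pi_*F^\vee)^\vee,M)$, and this replaces the use of the dualising line bundle. We define
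\[
\vir{\cR_\Gamma}=p^![\tL].
\]

\subsection{Absolute geometry: genus one} Let $g=1$ and $Y=\emptyset$. The construction of \cite[\S\S3--4]{RSPW} provides a proper birational morphism $\fB\to\fL$, and morphisms $C\leftarrow C'\to G$ of families over $\fB$, with $C'$ prestable and $G$ reduced. Both morphisms are isomorphisms over the locus of smooth curves, and at the generic points of the non-ghost components of $C$. In each fibre, the remaining components of $G$ form a subcurve with $H^1(\OO)=0$. The moduli space of \cite{RSPW} parametrises maps from $G$ which contract exactly those components and induce a stable map from $C$. Its virtual class is the virtual pullback of $[\fB]$.

\begin{prop}\label{prop:g1}
This class and $\vir{\cR_\Gamma}$ have the same pushforward to $\Mbar_\Gamma$.
\end{prop}

\begin{proof}
Virtual pullback commutes with proper pushforward, so we may replace both $\fB$ and $\tL$ by a common normal modification. Colour $G$ by its remaining components. Its sheaf $Q$ vanishes, so Proposition~\ref{prop:contract} gives a contraction $\rho\colon G\to\overline G$ with $R\rho_*\OO=\OO$ universally.

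The total spaces $C$ and $G$ are normal, being flat over a normal base with reduced fibres and smooth generic fibre. Hence $C'\to\Cbar$ and $C'\to\overline G$ both push $\OO$ forward to $\OO$. They contract the same curves, so $\overline G=\Cbar$. Composition with $\rho$ now identifies the two spaces of maps, together with their obstruction theories.
\end{proof}

The proof did not use the genus. Any way of removing the ghosts with the properties just listed leads to the same invariants.

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{lem:closed}, $\cR_\Gamma$ is projective over $\Mbar_\Gamma$, hence proper and Deligne--Mumford. The curves $C$ and $\Cbar$ have the same genus and $\dim\tL=\dim\fL$, so the virtual dimension is the usual one. Where $Q=0$, the blowup is trivial, and Proposition~\ref{prop:contract}(4) identifies the spaces and the obstruction theories.

For a smooth family of pairs over a smooth base, the same construction works over the product of $\tL$ with that base. Deformation invariance follows because $p^!$ commutes with Gysin maps. The Gorenstein curves are supplied by Proposition~\ref{prop:gor}, and the last assertion is Proposition~\ref{prop:g1}.
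\end{proof}

\begin{example}
A finite map of degree one from a connected reduced curve to $\PP^m$ is an isomorphism onto a line. So in degree one the reduced space of $\PP^m$ is empty for all $g>0$, and a line contributes only in genus zero.
\end{example}

\section{Stratification and transversality}

\noindent From now on we are in case (a) or (b), and $\Gamma$ is connected. Let $\fT_0\subseteq\fT$ be the normal crossings divisor $t_1\cdots t_k=0$. In case (b) it is the fibre over $0\in B$. Its preimages $\fL_0\subseteq\fL$ and $\tL_0\subseteq\tL$ are Cartier divisors, by Lemma~\ref{lem:local}.

For an ordered tuple $\mathbf m=(m_1,\dots,m_r)$ of positive integers, with $r\geq0$, let $\fD_{\mathbf m}$ parametrise objects of $\fL$ together with:
\begin{enumerate}
\item a double divisor of the expansion which is not smoothed in the family, and over which no distinguished node is smoothed;
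\item an ordering of the nodes over this divisor, for which the contact orders are $\mathbf m$.
\end{enumerate}
The forgetful morphism $\nu\colon\fD_{\mathbf m}\to\fL_0$ is finite and unramified. In the coordinates of Lemma~\ref{lem:local}, the branch belonging to the $i$th double divisor has ring
\begin{equation}\label{eq:branch}
\Lambda\big/\big(t_i,\ s_e:i(e)=i\big).
\end{equation}
Put $\tD_{\mathbf m}=\fD_{\mathbf m}\times_\fL\tL$.

\begin{prop}\label{prop:transverse}
The stacks $\tL_0$ and $\tD_{\mathbf m}$ are the blowups of $\fL_0$ and $\fD_{\mathbf m}$ in their own ghost ideals. As cycles,
\begin{equation}\label{eq:cycle}
[\tL_0]=\sum_{\mathbf m}\frac{m_1\cdots m_r}{r!}\,\nu_*[\tD_{\mathbf m}].
\end{equation}
\end{prop}

\begin{proof}
The first assertion can be checked on versal deformation rings. The equations of $\Lambda$, of $\Lambda/(t_1\cdots t_k)$ and of \eqref{eq:branch} do not involve $R$, so all three rings are flat over $R$. By Lemma~\ref{lem:local}, their ghost ideals are extended from one ideal $I_R\subseteq R$. Blowing up commutes with flat base change. The three blowups are therefore all pulled back from $\operatorname{Bl}_{I_R}\Spec R$, and the assertion follows.

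In particular, no irreducible component of $\tL_0$ or $\tD_{\mathbf m}$ lies over the zero locus of $I$. It suffices to check \eqref{eq:cycle} away from this locus, where the blowup is an isomorphism.

Locally, the divisor of $t_1\cdots t_k$ is the sum of the divisors of the $t_i$. Setting $t_i=0$ turns the equations indexed by the nodes over the $i$th divisor into $s_e^{m_e}=0$, and these $s_e$ occur in no other equation. So the divisor of $t_i$ is $\prod_{i(e)=i}m_e$ times the cycle of \eqref{eq:branch}. This branch occurs in $\coprod\fD_{\mathbf m}$ once for each of the $r!$ orderings of its nodes.
\end{proof}

\section{Splitting the boundary}

\noindent The normalisation of $\fT_0$ parametrises expansions with a chosen double divisor. Cutting along this divisor identifies it with a product $\fT_1\times\fT_2$ of stacks of expansions \cite{Li1,GV,ACFW}. In case (b) the factors belong to $(X_1,Y)$ and $(X_2,Y)$. In case (a) they belong to $(X,Y)$ and to the rubber. Over this product,
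\[
\cW=\cW_1\cup_Y\cW_2,\qquad\cE=\cE_1\cup_{B\Gm}\cE_2.
\]
We use the subscripts $1$ and $2$ for the objects attached to the two sides.

\subsection{Splitting the contraction} Cutting the source at the $r$ ordered nodes defines a morphism
\[
\fD_{\mathbf m}\to\fL_1\times\fL_2.
\]
The pieces inherit colourings, because no ghost passes through these nodes. Conversely, to glue two maps to $\cE_1$ and $\cE_2$ one must identify two objects of $B\Gm$ at each node. The glued map is predeformable, since the nodes are not smoothed and the contact orders match. Hence $\fD_{\mathbf m}$ is a $\Gm^r$-torsor over the open and closed substack of $\fL_1\times\fL_2$ on which the glued curve has the prescribed discrete data.

\begin{lemma}\label{lem:splitbase}
We have $\tD_{\mathbf m}=\fD_{\mathbf m}\times_{\fL_1\times\fL_2}(\tL_1\times\tL_2)$. The pullback of $\Cbar$ to $\tD_{\mathbf m}$ is obtained by gluing $\Cbar_1$ and $\Cbar_2$ nodally along their $r$ marked sections.
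\end{lemma}

\begin{proof}
Restriction to $C_1$ and $C_2$ gives a surjection $Q\to Q_1\oplus Q_2$ on $\fD_{\mathbf m}$. The gluing does not change a neighbourhood of the ghosts, so this map is bijective over Artinian local subschemes by \eqref{eq:artin}. It is therefore an isomorphism, and $I=I_1I_2$.

The blowup of $\fL_1\times\fL_2$ in $I_1I_2$ is $\tL_1\times\tL_2$, as one sees by blowing up the two ideals in turn. The first assertion now follows from Proposition~\ref{prop:transverse} and flatness of the torsor.

In particular, the ghost ideal is invertible on $\tD_{\mathbf m}$. By Proposition~\ref{prop:contract}(3), the pullback of $\Cbar$ is the contraction of $C_1\cup C_2$. The morphism $C_1\cup C_2\to\Cbar_1\cup\Cbar_2$ has the same fibres and pushes $\OO$ forward to $\OO$, so it is this contraction.
\end{proof}

\subsection{Splitting the virtual class} A map from $\Cbar_1\cup\Cbar_2$ is a pair of maps which agree at the nodes. It is finite if and only if both maps are finite. The induced map from the nodal curve is stable if and only if both halves are stable \cite[\S4]{Li1}. So Lemma~\ref{lem:splitbase} gives
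\begin{equation}\label{eq:fibre}
\cR_\Gamma\times_{\tL}\tD_{\mathbf m}=\coprod_\eta\ \cR_{\Gamma_1}\times_{Y^r}\cR_{\Gamma_2},
\end{equation}
where $\eta$ runs over the splittings with contact orders $\mathbf m$. The projection to $\cR_\Gamma$ is the gluing morphism $\gl_\eta$.

\begin{lemma}\label{lem:splitvir}
On the term of \eqref{eq:fibre} indexed by $\eta$, we have
\[
p^![\tD_{\mathbf m}]=\Delta^!\big(\vir{\cR_{\Gamma_1}}\times\vir{\cR_{\Gamma_2}}\big).
\]
\end{lemma}

\begin{proof}
Write $F=\cR_{\Gamma_1}\times_{Y^r}\cR_{\Gamma_2}$ and
\[
P=(\cR_{\Gamma_1}\times\cR_{\Gamma_2})\times_{\tL_1\times\tL_2}\tD_{\mathbf m}.
\]
The description of $\fD_{\mathbf m}$ as a torsor gives cartesian squares
\[
\begin{tikzcd}
F\arrow{r}\arrow{d} & P\arrow{r}{q}\arrow{d} & \cR_{\Gamma_1}\times\cR_{\Gamma_2}\arrow{d}\\
Y^r\arrow{r}{\Delta'} & (Y\times_{B\Gm}Y)^r\arrow{r} & Y^r\times Y^r.
\end{tikzcd}
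\]
The right-hand horizontal maps are $\Gm^r$-torsors. The map $\Delta'$ is a regular embedding, and each factor contributes $T_{Y/B\Gm}=T^{\log}|_Y$ to its normal bundle.

Give $p'\colon P\to\tD_{\mathbf m}$ the pullback of the product obstruction theory. Since virtual pullback commutes with flat pullback,
\[
p'^{\,!}[\tD_{\mathbf m}]=q^*\big(\vir{\cR_{\Gamma_1}}\times\vir{\cR_{\Gamma_2}}\big).
\]

On $F$, the curve $\Cbar$ has ordinary nodes $e_1,\dots,e_r$ along the gluing locus. Tensoring their normalisation sequence with $\bar f^*T^{\log}$ and pushing forward gives a triangle
\[
R\bar\pi_*\bar f^*T^{\log}\longrightarrow R\bar\pi_{1*}\bar f_1^*T^{\log}\oplus R\bar\pi_{2*}\bar f_2^*T^{\log}\longrightarrow\bigoplus_{a=1}^r\ev_{e_a}^*T^{\log}|_Y.
\]
The morphism \eqref{eq:pot} is functorial under restriction of sections to a closed subfamily. Applied to $\Cbar_1$, $\Cbar_2$ and the nodes, this shows that the dual triangle maps to the triangle of cotangent complexes of $F\to P\to\tD_{\mathbf m}$, exactly as in the gluing axiom of \cite{Behrend}. In derived terms, sections over a pushout form the fibre product of the spaces of sections. So the three obstruction theories are compatible, and $p^!=\Delta'^{\,!}p'^{\,!}$. Finally, $\Delta'^{\,!}q^*=\Delta^!$.
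\end{proof}

\begin{thm}\label{thm:master}
Let $\iota\colon\fT_0\to\fT$ be the inclusion. Then
\[
\iota^!\vir{\cR_\Gamma}=\sum_\eta\frac{m_1\cdots m_r}{r!}\,\gl_{\eta*}\Delta^!\big(\vir{\cR_{\Gamma_1}}\times\vir{\cR_{\Gamma_2}}\big).
\]
\end{thm}

\begin{proof}
Virtual pullback commutes with Gysin maps, and $\tL_0$ is a Cartier divisor. So the left-hand side is $p^!\iota^![\tL]=p^![\tL_0]$. Substitute \eqref{eq:cycle}, commute $p^!$ with the finite pushforward $\nu_*$, and apply Lemma~\ref{lem:splitvir}.
\end{proof}

\section{Degeneration of the target and of contact order}

\subsection{The degeneration formula}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The stack $\cR_{g,n}(W/B,\beta)$ is projective over Li's space by Lemma~\ref{lem:closed}, and so is proper over $B$. Over $B\setminus0$, the stack $\tL$ is the product of $B\setminus0$ with the blowup of the stack of coloured curves. Hence, for $b\neq0$, the fibre and the class $b^!\vir{\cR_{g,n}(W/B,\beta)}$ are the reduced space and class of $W_b$, summed over the curve classes mapping to $\beta$. Over $0$ we have $0^!=\iota^!$, and the formula is Theorem~\ref{thm:master}.
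\end{proof}

Let $\gamma_1,\dots,\gamma_n\in H^*(W)$, and put $\tau_a(\gamma_i)=\psi_i^a\ev_i^*\gamma_i$. A splitting distributes the interior markings into two sets $N_1$ and $N_2$. Write the class of the diagonal of $Y^r$ as $\sum_\delta\delta\otimes\delta^\vee$.

\begin{cor}\label{cor:numerical}
For $b\neq0$, with the usual signs for permuting odd classes,
\[
\Big\langle\prod_{i=1}^n\tau_{a_i}(\gamma_i)\Big\rangle^{W_b,\,\mathrm{red}}_{g,\beta}
=\sum_{\eta,\,\delta}\pm\frac{m_1\cdots m_r}{r!}
\Big\langle\prod_{i\in N_1}\tau_{a_i}(\gamma_i)\,\Big|\,\delta\Big\rangle^{X_1|Y,\,\mathrm{red}}_{\Gamma_1}
\Big\langle\prod_{i\in N_2}\tau_{a_i}(\gamma_i)\,\Big|\,\delta^\vee\Big\rangle^{X_2|Y,\,\mathrm{red}}_{\Gamma_2}.
\]
\end{cor}

\begin{proof}
The insertions are defined on $\cR_{g,n}(W/B,\beta)$, which is proper over $B$. Their integral against the Gysin pullback of the virtual class to a fibre is therefore independent of the fibre. Under $\gl_\eta$ they restrict to the corresponding insertions on the two factors. Apply Theorem~\ref{thmB} and the K\"unneth decomposition of the diagonal.
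\end{proof}

\subsection{Contact order}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Over a chart of $\fT$, the universal expansion of $(X,Y)$ is obtained by successively blowing up the boundary divisor over the hyperplanes $t_i=0$. Each blowup twists the normal bundle of the boundary by the ideal of that hyperplane. So the boundary $Y\times\fT\subseteq\cW$ has normal bundle $N_{Y|X}\boxtimes\OO(-\fT_0)$.

Near $x_j$, the preimage of the boundary is $\alpha_jx_j$. Restricting to the section $x_j$, whose cotangent line we denote by $L_j$, gives
\[
L_j^{-\alpha_j}\cong\ev_j^*N_{Y|X}\otimes\OO(-\fT_0).
\]
Thus $\OO(\fT_0)$ pulls back to a line bundle with first Chern class $\alpha_j\psi_j+\ev_j^*c_1(N_{Y|X})$. The result follows by pushing Theorem~\ref{thm:master} forward to $\cR_\Gamma(X|Y)$.
\end{proof}

\end{document}
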